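\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title{Smooth complete toric threefolds which are not homotopy equivalent to K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14M25, Secondary 14E30, 32J27, 57R19}
\keywords{complete variety, toric threefold, K\"ahler manifold, cohomology ring, extremal contraction}

\begin{abstract}
We exhibit smooth complete toric threefolds whose real cohomology rings
are not those of any compact K\"ahler manifold,
although they satisfy the hard Lefschetz theorem and the Hodge--Riemann relations.
We deduce that smooth complete complex varieties without the homotopy type of a projective manifold
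exist exactly in the dimensions $\geq 3$.
\end{abstract}

\maketitle

\section{Introduction}

A {\it variety} is an integral separated scheme of finite type over $\mathbb{C}$.
It is {\it complete} if it is compact in the classical topology.
Smooth complete varieties of dimension $\leq 2$ are projective, and this fails from dimension $3$ on.
Still, a smooth complete variety is topologically very close to a projective manifold.
It is birational to one, so it has the same fundamental group.
Its cohomology has a Hodge decomposition, and it is formal \cite{DGMS}.
Hironaka's non-projective threefold \cite{H} is even a deformation of K\"ahler manifolds.
One is thus led to ask whether every smooth complete variety, or at least every toric one,
is homotopy equivalent to a projective manifold.

We show that the answer is negative in the first possible dimension,
even if all compact K\"ahler manifolds are allowed:

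\begin{theorem}\label{toric}
There are smooth complete toric threefolds $X$, with arbitrarily large second Betti number,
such that $H^*(X;\mathbb{R})$ is not isomorphic, as a graded algebra,
to the real cohomology ring of any compact K\"ahler manifold.
\end{theorem}

\begin{theorem}\label{all}
For every $n \geq 3$, infinitely many homotopy types of smooth complete varieties of dimension $n$
contain no compact K\"ahler manifold.
\end{theorem}

In particular, these varieties are not deformation equivalent to K\"ahler manifolds.
For $n \geq 4$ our examples are products of toric threefolds with curves of genus $\geq 2$.
We make no claim about toric varieties of dimension $\geq 4$.

Moishezon threefolds with $b_2=1$ which are not homeomorphic to K\"ahler manifolds
have long been known, see for example \cite{O}.
They are not varieties, since a smooth complete variety of Picard number one is projective.
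In the toric case, the closest earlier results concern comparison with {\it toric} projective manifolds.
Delaunay \cite{D} proved that the polytope of a smooth projective toric threefold
has a triangular or a quadrilateral face,
while Suyama \cite{S} found smooth complete fans in $\mathbb{R}^3$ in which every ray has at least five neighbours.
Together with the rigidity theorem of \cite{BEMPP}, this gives toric threefolds
which are not homotopy equivalent to projective toric ones.
We are not aware of a published smooth complete variety
for which all projective manifolds have been excluded.

The {\it rank} of a class $x$ of degree $2$ on a closed oriented $6$-manifold
is the rank of the symmetric bilinear form $(a,b) \mapsto \int xab$ on $H^2$.
On our threefolds every non-zero class has rank $\geq 3$.
We show that a K\"ahler manifold with the same cohomology ring
must be projective and must have an extremal contraction,
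and such a contraction produces a non-zero class of rank $\leq 2$.
The use of this rank to study contractions of threefolds is taken from \cite{BCT,CT}.
Our proof of projectivity is an infinitesimal form of an argument of Deligne used by Voisin \cite{V}.
The fans themselves are not new: they result from an operation in \cite{S}.

Section 2 describes the fans.
Theorem \ref{toric} is proved in Section 3, and Theorem \ref{all} in Section 4.

\section{The fans}

A simplicial complex is {\it flag} if any set of pairwise adjacent vertices spans a face.
A {\it square} is a cycle of four edges in which opposite vertices are not adjacent.
We need smooth complete fans whose underlying simplicial $2$-spheres are flag and have no squares.

Fix integers $k \geq 5$ and $m \geq 1$.
Let $S$ be a smooth complete toric surface whose fan has $k$ rays,
with primitive generators $u_i \in \mathbb{Z}^2$ $(i \in \mathbb{Z}/k)$ in cyclic order.
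Such a surface is obtained from $\mathbb{P}^2$ by $k-3$ toric blow-ups.
In $\mathbb{Z}^3=\mathbb{Z}^2 \times \mathbb{Z}$, put
\begin{equation*}
e=(0,0,1), \qquad v_{i,j}=(u_i,j) \quad (i \in \mathbb{Z}/k,\ 0 \leq j \leq m).
\end{equation*}
Define $\Delta_{k,m}$ to be the collection of all faces of the cones in Table \ref{cones}.

\begin{table}[htbp]
\begin{center}
\begin{tabular}{|l|l|}
\hline
generators & range \\
\hline
$-e,\ v_{i,0},\ v_{i+1,0}$ & $i \in \mathbb{Z}/k$ \\
$v_{i,j},\ v_{i+1,j},\ v_{i,j+1}$ & $i \in \mathbb{Z}/k,\ 0 \leq j<m$ \\
$v_{i+1,j},\ v_{i,j+1},\ v_{i+1,j+1}$ & $i \in \mathbb{Z}/k,\ 0 \leq j<m$ \\
$e,\ v_{i,m},\ v_{i+1,m}$ & $i \in \mathbb{Z}/k$ \\
\hline
\end{tabular}
\caption{maximal cones of $\Delta_{k,m}$.}
\label{cones}
\end{center}
\end{table}

\begin{lemma}\label{fan}
$\Delta_{k,m}$ is a smooth complete fan, and its underlying sphere is flag and has no squares.
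\end{lemma}

\begin{proof}
Fix $i$, and let $(s,t,h)$ be the coordinates for the basis $(u_i,0),(u_{i+1},0),e$ of $\mathbb{Z}^3$.
In these coordinates each triple in Table \ref{cones} has determinant $\pm 1$.
The plane $s+t=1$ meets the wedge $\{s,t \geq 0\}$ in a strip $[0,1] \times \mathbb{R}$.
The cones with index $i$ divide this strip into two half-strips and $m$ unit boxes,
each box being cut along a diagonal.
So they subdivide the wedge.
The two wedges containing the half-plane $\mathbb{R}_{\geq 0}u_i \times \mathbb{R}$
subdivide it by the same rays $-e,v_{i,0},\ldots,v_{i,m},e$.
Since the wedges cover $\mathbb{R}^3$, we get a smooth complete fan.

It remains to show that every $3$-cycle bounds a triangle and every $4$-cycle has a chord.
(Four pairwise adjacent vertices are then impossible, as the sphere is not the boundary of a tetrahedron.)
The subcomplex spanned by the $v_{i,j}$ is the quotient of the strip $0 \leq j \leq m$
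in the regular triangular tiling of the plane by the translation $i \mapsto i+k$.
Each edge changes $i$ by at most $1$ and $k \geq 5$,
so a cycle of length $\leq 4$ in this subcomplex lifts to a cycle in the strip.
Both assertions hold there.

A $3$-cycle through $e$ is one of the triangles in the last row of the table.
A square through $e$ would contain two non-adjacent vertices of level $j=m$
and a common neighbour of them which is neither $e$ nor of level $m$.
Since $m \geq 1$, this neighbour is some $v_{i,m-1}$.
But its neighbours of level $m$ are $v_{i-1,m}$ and $v_{i,m}$, which are adjacent.
The vertex $-e$ is treated in the same way.
\end{proof}

Write $X_{k,m}$ for the toric threefold of $\Delta_{k,m}$.
The fan has $k(m+1)+2$ rays, so
\begin{equation}\label{b2}
b_2(X_{k,m})=k(m+1)-1.
\end{equation}
In the smallest case $k=5$, $m=1$, the sphere is the boundary of the icosahedron and $b_2=9$.

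\begin{remark}
The usual Hodge-theoretic tests do not separate $X_{k,m}$ from K\"ahler manifolds.
Deleting the $km$ diagonals gives a small contraction $X_{k,m} \to X_0$.
The piecewise linear function with values $j^2$ at $v_{i,j}$, $2m$ at $e$ and $0$ at $-e$
is strictly convex on each wedge with respect to the fan of $X_0$.
So $X_0$ is projective over $S$, hence projective.
The cohomology of $X_{k,m}$ is the intersection cohomology of $X_0$.
By \cite{dCM}, the pull-back of an ample class of $X_0$ therefore satisfies
the hard Lefschetz theorem and the Hodge--Riemann relations on $H^*(X_{k,m};\mathbb{R})$.
We do not use this below.
\end{remark}

\section{Proof of Theorem \ref{toric}}

In this section $X$ is any smooth complete toric threefold
whose underlying sphere $K$ is flag and has no squares.
Adjacency always refers to $K$.
The hypotheses give at once:
\begin{itemize}
\item[(A)] Two adjacent vertices have exactly two common neighbours, and these are not adjacent.
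\item[(B)] The common neighbours of two distinct non-adjacent vertices are pairwise adjacent.
\end{itemize}

For a vertex $v$, let $\lambda_v \in \mathbb{Z}^3$ be the primitive generator of its ray,
and let $D_v \in H^2(X;\mathbb{Z})$ be the class of its invariant divisor.
We use the following standard facts \cite[Chapters 3 and 5]{F}.
The manifold $X$ is simply connected, and the classes $D_v$ generate its cohomology ring.
They satisfy $\sum_v \lambda_v \otimes D_v=0$,
and $D_vD_w=0$ if $v$ and $w$ are distinct and not adjacent.
For a triangle $uvw$ we have $\int D_uD_vD_w=1$.

For $x \in H^2(X;\mathbb{C})$, put
\begin{equation*}
x_{vw}=\int_X xD_vD_w, \qquad N_x(v)=\{w \neq v \mid x_{vw} \neq 0\}.
\end{equation*}
The rank of $x$ is the rank of the symmetric matrix $(x_{vw})$.
Every element of $N_x(v)$ is adjacent to $v$, and $w \in N_x(v)$ if and only if $v \in N_x(w)$.

\begin{lemma}\label{balance}
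If the elements of $N_x(v)$ are pairwise adjacent, then $N_x(v)$ is empty.
If $N_x(v)$ is empty for every $v$, then $x=0$.
\end{lemma}

\begin{proof}
Multiplying the linear relation by $xD_v$ gives $\sum_w x_{vw}\lambda_w=0$.
If the elements of $N_x(v)$ are pairwise adjacent, then $\{v\} \cup N_x(v)$ is a face,
so the corresponding vectors $\lambda_w$ are linearly independent.
Hence $x_{vw}=0$ for all $w$, including $w=v$.
If this holds for every $v$, then $x=0$ by Poincar\'e duality, because the products $D_vD_w$ span $H^4$.
\end{proof}

\begin{prop}\label{rank}
Every non-zero class $x \in H^2(X;\mathbb{R})$ has rank $\geq 3$.
\end{prop}

\begin{proof}
Call a triple $(a,v,b)$ {\it open} if $a$ and $b$ are distinct non-adjacent elements of $N_x(v)$.
By Lemma \ref{balance}, an open triple exists.
We claim that for some open triple $(a,v,b)$
there is a vertex $c \in N_x(b)$ which is neither equal nor adjacent to $v$.

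Assume the contrary, and let $(a,v,b)$ be open.
By (A), the vertices $v,b$ have two common neighbours $p,q$, and our assumption gives $N_x(b) \subset \{v,p,q\}$.
The set $N_x(b)$ contains $v$, so by Lemma \ref{balance} it contains two non-adjacent vertices.
These must be $p$ and $q$.
Thus
\begin{equation}\label{both}
\text{if $(a,v,b)$ is open, then both common neighbours of $v,b$ lie in $N_x(b)$.}
\end{equation}
In particular, $(p,b,q)$ and $(q,b,p)$ are open.
By (A), the common neighbours of $b,q$ are $v$ and a vertex $r \neq v$ which is not adjacent to $v$.
Applying \eqref{both} to these two triples, we get $v,r \in N_x(q)$ and $v \in N_x(p)$.
So $(p,v,q)$ is open and $r \in N_x(q)$, against our assumption.
This proves the claim.

Take $a,v,b,c$ as in the claim.
Then $c \neq a$, since $a$ is adjacent to $v$.
Also $c$ is not adjacent to $a$, since otherwise $a,v,b,c$ would be a square.
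The submatrix with rows $a,v,b$ and columns $v,b,c$ is therefore
\begin{equation*}
\left(\begin{array}{ccc}
x_{av} & 0 & 0 \\
x_{vv} & x_{vb} & 0 \\
x_{bv} & x_{bb} & x_{bc}
\end{array}\right),
\end{equation*}
and its three diagonal entries are non-zero.
\end{proof}

\begin{prop}\label{projective}
Let $Y$ be a compact K\"ahler manifold with $H^*(Y;\mathbb{R}) \cong H^*(X;\mathbb{R})$ as graded algebras.
Then $Y$ is a projective threefold with $h^{1,0}=h^{2,0}=h^{3,0}=0$.
\end{prop}

\begin{proof}
Clearly $Y$ is connected of dimension $3$, and $h^{1,0}=h^{3,0}=0$ because $X$ has no odd cohomology.
Identify the two algebras.
Let $\delta$ be the operator on $H^*(Y;\mathbb{C})$ which is multiplication by $p-q$ on $H^{p,q}$.
It is a derivation, and $\delta\overline{a}=-\overline{\delta a}$.

Fix a vertex $v$, with neighbours $b_1,\ldots,b_l$ in cyclic order.
Call a vertex {\it far} if it is neither equal nor adjacent to $v$.
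Put
\begin{equation*}
z=\delta D_v-cD_v, \qquad c=\int (\delta D_v)D_{b_1}D_{b_2},
\end{equation*}
so that $z_{b_1b_2}=0$.
We show that $z=0$.

Let $w,w'$ be far.
Applying $\delta$ to $D_vD_w=0$ gives $(\delta D_v)D_w=-D_v\,\delta D_w$.
Multiplying by $D_{w'}$ and using $D_vD_{w'}=0$, we find $z_{ww'}=0$.
So $N_z(w)$ consists of common neighbours of $v$ and $w$.
By (B) and Lemma \ref{balance}, $N_z(w)$ is empty for every far $w$.

It follows from this and (A) that $N_z(b_i) \subset \{v,b_{i-1},b_{i+1}\}$, with indices modulo $l$.
If $b_{i-1} \notin N_z(b_i)$, then $N_z(b_i)$ is empty by Lemma \ref{balance},
and hence $b_i \notin N_z(b_{i+1})$.
Starting from $b_1 \notin N_z(b_2)$, we see that all the $N_z(b_i)$ are empty.
Then $N_z(v)$ is empty too, and $z=0$ by Lemma \ref{balance}.

Thus the non-zero real class $D_v$ is an eigenvector of $\delta$.
Its eigenvalue $c$ is an integer, and conjugation gives $c=-c$.
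So every $D_v$ has type $(1,1)$, whence $h^{2,0}=0$.
By Kodaira's embedding theorem, $Y$ is projective.
\end{proof}

We now recall two results on a smooth projective threefold $Y$.
\begin{itemize}
\item (Miyaoka \cite{Mi}) If $K_Y$ is nef, then $(3c_2-c_1^2) \cdot H \geq 0$ for every nef divisor $H$.
\item (Mori \cite[Chapter 3]{Mo}) If $K_Y$ is not nef,
there is a surjective morphism $\varphi \colon Y \to Z$ to a normal projective variety
whose Picard number is one less than that of $Y$.
Either $\dim Z \leq 2$, or $\varphi$ is birational and maps a prime divisor $E$ to a curve or a point.
\end{itemize}

\begin{lemma}\label{mori}
A smooth projective threefold $Y$ with $h^{1,0}=h^{2,0}=h^{3,0}=0$
has a non-zero class $x \in H^2(Y;\mathbb{R})$ of rank $\leq 2$.
\end{lemma}

\begin{proof}
We may assume $b_2(Y) \geq 3$.
By Riemann--Roch, $K_Y \cdot c_2=-24\chi(\mathcal{O}_Y)=-24$.
If $K_Y$ were nef, Miyaoka's inequality would give $3K_Y \cdot c_2 \geq K_Y^3 \geq 0$.
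So $K_Y$ is not nef, and we have $\varphi \colon Y \to Z$ as above.
Since $h^{2,0}=0$, divisor classes span $H^2(Y;\mathbb{R})$.
Hence the line bundles pulled back from $Z$ span a hyperplane $W \subset H^2(Y;\mathbb{R})$.

If $\dim Z \leq 2$, let $x$ be any non-zero element of $W$.
Otherwise let $x$ be the class of $E$, which is non-zero because $Y$ is projective.
In both cases $\int xab=0$ for all $a,b \in W$, by the projection formula.
A symmetric bilinear form which vanishes on $W \times W$ for a hyperplane $W$ has rank $\leq 2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{toric}]
If a compact K\"ahler manifold had the real cohomology ring of $X$,
then by Proposition \ref{projective} and Lemma \ref{mori}
this ring would contain a non-zero class of rank $\leq 2$.
The rank depends only on the graded algebra, so this contradicts Proposition \ref{rank}.
By Lemma \ref{fan} we may take $X=X_{k,m}$, and the numbers \eqref{b2} are unbounded.
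\end{proof}

\section{Proof of Theorem \ref{all}}

We show that a K\"ahler manifold homotopy equivalent to the product of $X$ with some curves
contains a K\"ahler threefold with the cohomology ring of $X$.
The tool is the following generic vanishing lemma.
An argument of this kind over abelian varieties appears in \cite{LMW}.

\begin{lemma}\label{vanishing}
Let $B=C_1 \times \cdots \times C_r$ be a product of compact Riemann surfaces of genus $\geq 2$,
and let $Q$ be a bounded constructible complex of sheaves of $\mathbb{C}$-vector spaces on $B$.
If $H^*(B,Q \otimes L)=0$ for every local system $L$ of rank one, then $Q=0$ in the derived category.
\end{lemma}

\begin{proof}
First let $r=1$, and let $g$ be the genus.
A simple perverse sheaf $P$ on $B$ is either a skyscraper sheaf or $j_*V[1]$,
where $V$ is an irreducible local system on the complement $j \colon U \hookrightarrow B$ of a finite set.
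In the second case $H^{\pm 1}(B,P \otimes L)=0$ unless $V \otimes L|_U$ is trivial, and
\begin{equation*}
\chi(B,P \otimes L)=(2g-2)\operatorname{rank}V
+\sum_{b \in B \setminus U}\bigl(\operatorname{rank}V-\dim (j_*V)_b\bigr)>0.
\end{equation*}
So in both cases, for all $L$ with at most one exception,
$H^*(B,P \otimes L)$ is non-zero and concentrated in degree $0$.
Choose $L$ which is not exceptional for any of the finitely many
simple constituents of the perverse cohomology sheaves ${}^p\mathcal{H}^i(Q)$.
Then $H^*(B,{}^p\mathcal{H}^i(Q) \otimes L)$ is concentrated in degree $0$,
and it is non-zero if ${}^p\mathcal{H}^i(Q) \neq 0$.
The perverse spectral sequence degenerates and identifies this group with $H^i(B,Q \otimes L)=0$.
Hence $Q=0$.

For $r \geq 2$, write $B=C_1 \times B'$, with projections $p$ and $p'$.
Let $L'$ be a local system of rank one on $B'$.
By the projection formula and the case $r=1$, we have $Rp_*(Q \otimes p'^*L')=0$.
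By proper base change, the restriction of $Q$ to each fibre $\{c\} \times B'$ satisfies the hypothesis of the lemma.
It vanishes by induction on $r$, so $Q=0$.
\end{proof}

We also need the following refinement of the Siu--Beauville theorem, due to Catanese \cite{C}.
Let $Y$ be a compact K\"ahler manifold, and suppose that $\pi_1(Y)$ maps onto
the fundamental group of a closed orientable surface of genus $g \geq 2$ with finitely generated kernel.
Then, up to an isomorphism of the target, this homomorphism is induced by
a holomorphic map from $Y$ onto a compact Riemann surface of genus $g$.

\begin{proof}[Proof of Theorem \ref{all}]
For $n=3$, apply Theorem \ref{toric}.
Let $n \geq 4$, let $X=X_{k,m}$, and let $B=C_1 \times \cdots \times C_{n-3}$
be a product of smooth projective curves of genus $2$.
Then $X \times B$ is a smooth complete variety of dimension $n$.
Suppose that $(h,f) \colon Y \to X \times B$ is a homotopy equivalence, with $Y$ compact K\"ahler.

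Since $X$ is simply connected, each map $\pi_1(Y) \to \pi_1(C_i)$ is onto with finitely generated kernel.
The curves $C_i$ are aspherical.
So by Catanese's theorem we may assume that $f$ is holomorphic,
after replacing each $C_i$ by a homotopy equivalent curve and changing $f$ by a homotopy.

A class in $H^d(Y;\mathbb{C})$ is the same as a morphism $\mathbb{C}_B[-d] \to Rf_*\mathbb{C}_Y$
in the derived category.
Thus $h^*$ defines a morphism
\begin{equation*}
\theta \colon \bigoplus_d H^d(X;\mathbb{C}) \otimes \mathbb{C}_B[-d] \longrightarrow Rf_*\mathbb{C}_Y.
\end{equation*}
Its cone $Q$ is constructible, because $f$ is proper and holomorphic.
For a local system $L$ of rank one on $B$, the morphism $\theta \otimes L$ induces on cohomology, up to signs, the map
\begin{equation*}
H^*(X;\mathbb{C}) \otimes H^*(B,L) \longrightarrow H^*(Y,f^*L),
\qquad \alpha \otimes \beta \mapsto h^*\alpha \cup f^*\beta.
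\end{equation*}
This map is bijective by the K\"unneth formula, since $(h,f)$ is a homotopy equivalence.
Hence $Q=0$ by Lemma \ref{vanishing}.

Taking stalks, we see that $h$ induces a ring isomorphism $H^*(X) \to H^*(f^{-1}(b))$ for every $b \in B$,
with complex and therefore with real coefficients.
If $b$ is a regular value of $f$, then $f^{-1}(b)$ is a compact K\"ahler manifold.
This is impossible by Section 3.
Finally, \eqref{b2} shows that the varieties $X_{k,m} \times B$ represent infinitely many homotopy types.
\end{proof}

\end{document}
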